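# A lower bound of 0.852 for the dimension of planar pinned distance sets

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $E\subset\mathbb R^2$ be a Borel set of Hausdorff dimension greater than 1. We prove that $\{|x-y|:x\in E\}$ has Hausdorff dimension at least $0.8522\ldots$ for all $y$ outside a set of dimension at most 1. Shmerkin's bound was $29/42$, and the best previous bound, due to Iosevich and Yavicoli, was $0.7813\ldots$. We also prove that some $y\in E$ has a pinned distance set of dimension 1 once $\dim E>1.1931$. The previous threshold was $5/4$.

## 1. Introduction

Write $\dim$ for Hausdorff dimension and $\Delta_yE=\{|x-y|:x\in E\}$. Let $E\subset\mathbb R^2$ be Borel, with $s=\dim E$. The pinned Falconer conjecture says that if $s>1$, then $\Delta_yE$ has positive length for some $y\in E$.

OpenAI recently proved the *unpinned* conjecture [OAI]; see also [BIY, I+]. To my knowledge the pinned problem remains open, even with "dimension 1" in place of "positive length".

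### Previous results

For $s>1$, Shmerkin [Sh] proved that $\dim\Delta_yE>29/42$ outside a set of pins of dimension at most 1. This improved on Keleti–Shmerkin [KS]. With the same bound on the exceptional set:

- Liu [L] obtained $\min\{1,s-1/3\}$.
- Stull [St] obtained $1/2+s/4$.
- Iosevich and Yavicoli [IY] obtained the current record $0.7813\ldots$, with refinements depending on $s$.

For $\sup_{y\in E}\dim\Delta_yE$, there are also the bounds $s(4-s)/(5-s)$ of Fiedler–Stull [FS] and $\min\{1,(4s-2)/3\}$ of Liu [L]. At $s=1$ the best bound is $3/4$ [C+]. Guth, Iosevich, Ou and Wang [GIOW] proved the pinned conjecture for $s>5/4$. This was also the best threshold for full dimension.

### New results

Put
$$
\alpha_*=\frac{10-3e}{24-7e}=0.3711\ldots,\qquad
\Phi(s,\rho)=\min\Big\{1,\ \frac{(3-2\alpha_*)s+\rho+\alpha_*}{5-2\alpha_*}\Big\}.
$$
In particular,
$$\Phi(1,1)=\frac{86-25e}{100-29e}=0.85229\ldots$$

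**Theorem 1.** *Let $E\subset\mathbb R^2$ be Borel and let $s=\dim E$.*

*(a) If $s>1$ and $1\le\rho<2$, then*
$$\dim\{y\in\mathbb R^2:\dim\Delta_yE<\Phi(s,\rho)\}\le\rho .$$

*(b) If $s\ge1$, then $\sup_{y\in E}\dim\Delta_yE\ge\Phi(s,s)$.*

*(c) Let $s_*=\frac{5-3\alpha_*}{4-2\alpha_*}=1.19304\ldots$. If $s>s_*$, then $\dim\Delta_yE=1$ for all $y$ outside a set of dimension at most $s_*$, and hence for some $y\in E$.*

| | Best previous | Theorem 1 |
|---|---|---|
| Bound for $s>1$, exceptional pins of dimension $\le1$ | $0.7813\ldots$ [IY] | $0.8522\ldots$ |
| Supremum over $y\in E$ when $s=1$ | $3/4$ [C+] | $0.8522\ldots$ |
| Threshold for full dimension at some $y\in E$ | $5/4$ [GIOW] | $1.1930\ldots$ |
| Threshold for full dimension, exceptional pins of dimension $\le1$ | $4/3$ [L] | $1.2785\ldots$ |

For every $s>1$, the value $\Phi(s,1)$ exceeds the corresponding bounds of [IY, L, St] whenever those are less than 1. We do not prove the full pinned conjecture, and (c) does not assert positive length.

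### Method and credit

If few distances occur from $y$, then many pairs in $E$ have their perpendicular bisector through $y$. The direction of such a bisector is the average of two angles, so it can be studied through a problem about sums. This idea comes from the work of Székely [Sz], Solymosi–Tóth [ST] and Katz–Tardos [KT] on finite sets. Stull [St] used bisectors together with Kolmogorov complexity. Iosevich and Yavicoli [IY] first combined the Katz–Tardos and Ren–Wang theorems in this problem.

We prove two new inequalities, valid however the set and the pins are distributed across scales.

- Lemma 4 bounds the loss in the distance in terms of the last scale at which the points of $E$ on a circle about $y$ branch.
- Lemma 5 shows that such branching forces the pins to be sparse at a complementary scale. It is an information-theoretic analogue of $L^2$ ball inflation (compare [GLW]).

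When the two inequalities are added, the unknown branching scale cancels. An induction on scales then finishes the proof.

## 2. Three quoted theorems

A family of dyadic $\Delta$-squares is a *$(\Delta,T,C)$-set* if every ball of radius $r\in[\Delta,1]$ meets at most a fraction $Cr^T$ of them. A *dyadic $\Delta$-tube* is the union of the lines whose (slope, intercept) lies in a given dyadic $\Delta$-square of $[-1,1)\times\mathbb R$. Non-concentration of tubes refers to these parameter squares. Put
$$\gamma(S,T)=\min\{T,\ (S+T)/2,\ 1\}.$$

**Theorem A** (Ren–Wang [RW, Theorem 4.1]). *Let $0<S\le1$, $0<T\le2$ and $\varepsilon>0$. There is $\eta_0>0$ such that the following holds for small dyadic $\Delta$. Let $\mathcal P$ be a nonempty $(\Delta,T,\Delta^{-\eta_0})$-set of squares in $[0,1)^2$. For each $P\in\mathcal P$, let $\mathcal T(P)$ be a $(\Delta,S,\Delta^{-\eta_0})$-set of $N$ dyadic tubes meeting $P$. Then*
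$$\Big|\bigcup_P\mathcal T(P)\Big|\gtrsim N\Delta^{-\gamma(S,T)+\varepsilon}.$$

**Theorem B** (Katz–Tardos [KT, Corollary 5]). *For every $0<\alpha<\alpha_*$ there are $k\ge3$ and $C$ with the following property. Suppose $N$ pairwise disjoint $k$-element subsets of $\mathbb R$ are given, and $\Sigma$ contains every sum of two distinct elements of the same subset. Then $N\le C|\Sigma|^{1/\alpha}$.*

For $\alpha=1/3$ this is trivial with $k=3$, since three numbers are determined by their pairwise sums. Using only that case, our proof gives $11/13$ in place of $0.8522\ldots$ and $6/5$ in place of $s_*$.

A measure is *$s$-Frostman* if $\mu(B(x,r))\le Cr^s$ for all balls.

**Theorem C** (Orponen–Shmerkin–Wang [OSW, Corollary 2.21, arXiv numbering]). *Let $0<s'<s\le1$. Let $\mu,\nu$ be $s$-Frostman probability measures on $\mathbb R^2$ that have disjoint compact supports and vanish on lines. Then there are a constant $C$ and a Borel set $\Omega$ with $(\mu\times\nu)(\Omega)>0$ such that*
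$$\mu\{X\in\mathbf T:(X,Y)\in\Omega\}\le Cr^{s'}$$
*for every $Y\in\operatorname{supp}\nu$ and every tube $\mathbf T$ of width $r$ containing $Y$.*

## 3. Normalized complexity

We use prefix Kolmogorov complexity $K$ relative to an oracle; see [LV]. The constants in the standard inequalities do not depend on the oracle. Logarithms are to base 2.

Fix integers $n_j\to\infty$, an oracle for each $j$, and a nonprincipal ultrafilter on $\mathbb N$. In Sections 3–7, points, lines and finite sets are sequences indexed by $j$, and we suppress $j$. Exponents are fixed real numbers. Limits and $o(1)$ terms are taken along the ultrafilter. Put $\delta=2^{-n}$. As a side length or dilation factor, $\delta^a$ means $2^{-\lfloor an\rfloor}$, and $\delta^{-a}$ is its reciprocal.

A *datum* is a sequence of finite objects, each coded by $O(n)$ bits. For data $U,V,W$, define
$$
H(U\mid V)=\lim\frac{K(U\mid V)}n,\qquad I(U:V\mid W)=H(U\mid W)-H(U\mid V,W).
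$$
We use three standard facts.

- **(K1)** Conditioning does not increase $H$, and $H(U,V\mid W)=H(V\mid W)+H(U\mid V,W)$ by symmetry of information. Thus $H$ and $I$ obey the usual rules for entropy and mutual information.
- **(K2)** Fewer than $2^{m+1}$ strings $U$ satisfy $K(U\mid V)\le m$. They can be enumerated from $V$ and $m$.
- **(K3)** If $U$ lies in a set $\mathcal S$ that can be enumerated from $V$ and $o(n)$ further bits, then $K(U\mid V)\le\log|\mathcal S|+o(n)$.

We say that $V$ *determines* $U$ if $H(U\mid V)=0$. We write $U\equiv V$ if each determines the other.

For a bounded sequence $z$ in $\mathbb R^m$, let $z_a$ be the dyadic cube of side $\delta^a$ containing $z$. By (K3), $H(z_b\mid z_a)\le m(b-a)$ for $a\le b$. Also $z_a\equiv z'_a$ whenever $|z-z'|\le\delta^{a-o(1)}$. For a line $\ell$ meeting a bounded region, define $\ell_a$ in the same way, using its direction angle and signed distance from the origin. Computable bi-Lipschitz changes of coordinates give equivalent data.

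The next lemma translates Theorem A into this language. Compare [CS].

**Lemma 2.** *Let $0<S\le1$, $0<T\le2$ and $\varepsilon>0$. There is $C=C(S,T,\varepsilon)$ with the following property. Let $z$ be a bounded point, $\ell$ a line through $z$ with direction angle $\phi$, and $W$ a datum. Let $L>0$ and $\eta\ge0$, and suppose that*
$$
H(z_\tau\mid W)\ge T\tau-\eta,\qquad H(\phi_\tau\mid z_L,W)\ge S\tau-\eta\qquad(0\le\tau\le L).
$$
*Then*
$$I(z_L:\ell_L\mid W)\ge(\gamma(S,T)-\varepsilon)L-C\eta.$$

In particular, $\eta=0$ gives the bound $\gamma(S,T)L$. If $S,T$ are fixed, $L\le h$, and $\eta=o(h)$ as $h\to0$, we get the bound $\gamma(S,T)L-o(h)$.

*Proof.* Take $\eta_0$ from Theorem A and put $C=2/\eta_0$. We may assume $\eta\le\eta_0L/2$, since otherwise the claimed bound is negative. After a fixed rational similarity, $z\in[0,1)^2$ and $\ell$ has slope in $[-1,1)$. We then regard $\ell_L$ as a dyadic $\Delta$-tube, where $\Delta=\delta^L$.

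Fix an integer $J>4/\eta_0$. Let $\Gamma$ be the set of pairs $(P,\mathbf T)$, consisting of a $\Delta$-square in $[0,1)^2$ and a $\Delta$-tube meeting it, such that
$$
\begin{aligned}
K(\mathbf T\mid W)&\le K(\ell_L\mid W),\\
K(P\mid P_\tau,W)&\le K(z_L\mid z_\tau,W),\\
K(\mathbf T\mid \mathbf T_\tau,P,W)&\le K(\ell_L\mid\ell_\tau,z_L,W)
\end{aligned}
$$
for $\tau=0,L/J,\ldots,L$. Here $P_\tau$ and $\mathbf T_\tau$ are the dyadic ancestors at scale $\delta^\tau$.

Put $h_1=H(z_L\mid W)$ and $h_2=H(\ell_L\mid z_L,W)$. The set $\Gamma$ contains $(z_L,\ell_L)$ and can be enumerated from $W$ and $O(\log n)$ bits. Hence $|\Gamma|\ge\delta^{-h_1-h_2+o(1)}$.

By (K2) with $\tau=0$, at most $\delta^{-h_1-o(1)}$ squares occur in $\Gamma$, each with at most $\delta^{-h_2-o(1)}$ tubes. So there is a family $\mathcal P$ of $\delta^{-h_1+o(1)}$ squares, each occurring with at least $N=\delta^{-h_2+o(1)}$ tubes. Let $\mathcal T(P)$ consist of exactly $N$ of these tubes.

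For each grid value $\tau$, (K2) and the chain rule show that a $\delta^\tau$-square contains at most a fraction $\delta^{T\tau-\eta-o(1)}$ of $\mathcal P$. Likewise, a $\delta^\tau$-tube contains at most a fraction $\delta^{S\tau-\eta-o(1)}$ of $\mathcal T(P)$. Passing to intermediate radii costs a factor $O(\Delta^{-2/J})$. Thus Theorem A applies.

The total number of tubes is at most $\delta^{-H(\ell_L\mid W)-o(1)}$. Therefore $H(\ell_L\mid W)\ge h_2+(\gamma(S,T)-\varepsilon)L$. ∎

## 4. The main proposition

Let $x,y\in\delta\mathbb Z^2$ satisfy $|y|\le1/10$ and $|x-(1,0)|\le1/10$. Write
$$x-y=d\,\mathbf e_\theta,\qquad \mathbf e_\theta=(\cos\theta,\sin\theta),\qquad |\theta|<1.$$

**Proposition 3.** *Let $s,\rho\ge1$. Suppose that*
$$
I(x:y)=0,\qquad H(\theta_1\mid y)=1,\qquad H(x_a)\ge sa,\qquad H(y_a)\ge\rho a\quad(0\le a\le1).
$$
*Then $H(d_1\mid y)\ge\Phi(s,\rho)$.*

We assume these hypotheses through Section 7. They imply that $H(\theta_a\mid y)=a$ for all $a\le1$. Given $y$, we have $x_a\equiv(d_a,\theta_a)$.

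Fix $0<\alpha<\alpha_*$, take $k$ from Theorem B, and put
$$c=1-\alpha\in(1/2,1).$$
Define the Lipschitz functions
$$
\kappa(b)=b-H(d_b\mid y),\qquad g(a)=H(y_a)-a,\qquad \Psi(b,a)=H(d_b,\theta_a\mid y).
$$
The loss $\kappa$ is nondecreasing, and $\kappa(0)=0$. The function $g$ is 1-Lipschitz, with $g(0)=0$ and $g(a)\ge(\rho-1)a\ge0$. The function $\Psi$ is nondecreasing and 1-Lipschitz in each variable.

For $a\le b$, put
$$
m_b(a)=H(x_a\mid y,d_b)=\Psi(b,a)-\Psi(b,0),\qquad M(b)=m_b(b).
$$
Thus $m_b$ describes the branching of the possible points $x$ in an annulus of width $\delta^b$ about $y$. We have
$$
m_b(a)\le M(a),\qquad M(b)=H(x_b)-H(d_b\mid y)\ge(s-1)b+\kappa(b).\tag{1}
$$

## 5. The bisector inequality

**Lemma 4.** *Let $b\in(0,1]$ satisfy $\kappa(b')<\kappa(b)$ for all $b'<b$. Let $t$ be the least number with $m_b(t)=M(b)$. Then $0<t\le b/2$, and*
$$
2\big(\kappa(b)-\kappa(t)\big)+g(b-t)\le c\,(b-2t).\tag{2}
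$$

*Proof.* By (1), $M(b)\ge\kappa(b)>0$, so $t>0$. Fix $0<\varepsilon<t/3$ and put
$$a=t-\varepsilon,\qquad t'=t-3\varepsilon,\qquad W=(y,d_b,x_a).$$
By the choice of $t$, we have $H(x_t\mid W)=m_b(t)-m_b(a)>0$.

**Step 1: independent points on the same circle.** We use a standard copying device (compare [HRSV]). For a point $x'$, write $x'-y=d'\mathbf e_{\theta'}$. Let $\mathcal S$ be the set of $x'\in\delta\mathbb Z^2$ with $x'_a=x_a$, $d'_b=d_b$, and
$$
K(x')\le K(x),\qquad K(x'\mid\theta'_1,y)\le K(x\mid\theta_1,y),\qquad K(x'\mid x'_t,W)\le K(x\mid x_t,W).
$$
Dyadic roundings of lengths and arguments of rational vectors are computable. So $\mathcal S$ can be enumerated from $W$ and $O(\log n)$ bits. Since $x\in\mathcal S$, we get $|\mathcal S|\ge\delta^{-H(x\mid W)+o(1)}$.

Let $N$ be a large fixed integer. By (K2), there are $x^1,\ldots,x^N\in\mathcal S$ with
$$H(x^1,\ldots,x^N\mid W)\ge N\,H(x\mid W).$$
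On the other hand, $(x^i,y)$ determines $W$, so
$$
H(x^i\mid W)=H(x^i\mid y)-H(W\mid y)\le H(x^i)-H(W\mid y)\le H(x)-H(W\mid y)=H(x\mid W).
$$
By subadditivity, all these inequalities are equalities. Write $x^i-y=d^i\mathbf e_{\theta^i}$. Using also the last two conditions defining $\mathcal S$, we obtain, for $i\ne l$,
$$
I(x^i:x^l\mid W)=0,\qquad I(x^i:y)=0,\qquad H(\theta^i_1\mid y)=1,\qquad H(x^i_t\mid W)>0.\tag{3}
$$

By the first and last of these, $x^l$ does not determine $x^i_t$. Hence
$$|x^i-x^l|=\delta^{r_{il}+o(1)}\quad\text{for some }a\le r_{il}<t.$$
Since $|d^i-d^l|\le\delta^b$ and $b\ge t$, also $|\theta^i-\theta^l|=\delta^{r_{il}+o(1)}$.

**Step 2: the direction of a bisector.** Put $\phi^{il}=(\theta^i+\theta^l)/2$ and $P_{il}(\tau)=H(\phi^{il}_\tau\mid y)$. Since $\phi^{il}_a\equiv\theta_a$, we have $P_{il}(\tau)=\tau$ for $\tau\le a$.

Fix $\tau\in[t,1]$. We claim that among any $k$ indices there are two with
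$$P_{il}(\tau)\ge a+\alpha(\tau-a).\tag{4}$$
The $k$ integers $q_i=\lfloor\delta^{-\tau}\theta^i\rfloor$ are distinct, because $r_{il}<\tau$. Put
$$m=\max_{i\ne l}K(q_i+q_l\mid y,\theta_a),\qquad \Sigma=\{q\in\mathbb Z:K(q\mid y,\theta_a)\le m\}.$$
Enumerate the $k$-element sets of integers whose pairwise sums all lie in $\Sigma$. Keep a set if it is disjoint from all sets kept earlier. By Theorem B, the union of the kept sets has $O(2^{m/\alpha})$ elements. This union can be enumerated from $y,\theta_a,m$, and it contains some $q_i$. Thus (3) and (K3) give
$$
\tau-a=H(q_i\mid y,\theta_a)\le\frac1\alpha\lim\frac mn=\frac1\alpha\max_{i\neq l}\big(P_{il}(\tau)-a\big).
$$
This proves (4).

We need one pair that works for all $\tau$. Partition the 1-Lipschitz functions $[0,1]\to[0,1]$ into finitely many classes of diameter at most $\varepsilon$ in the supremum norm. Colour each pair $\{i,l\}$ by the class of $P_{il}$. If $N$ is large enough in terms of $k$ and $\varepsilon$, Ramsey's theorem gives $k$ indices whose pairs all have the same colour.

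Relabel two of these indices as $1,2$, and put $\phi=\phi^{12}$. By (4),
$$P_{12}(\tau)\ge\tau-c(\tau-a)-\varepsilon$$
for $\tau\ge t$. The same bound holds on $[a,t]$, where $P_{12}\ge a$. Since $2c\ge1$ and $t'=a-2\varepsilon$, we conclude that
$$
H(\phi_\tau\mid y)\ge\tau-c(\tau-t')_+\qquad(0\le\tau\le1).\tag{5}
$$

For the rest of the proof, put
$$
r=r_{12},\qquad\sigma=b-r>0,\qquad Z=(x^1_b,x^2_b),\qquad D(p)=p-I(y_p:Z).
$$
Note that $D(0)=0$. For a given $p$, let $y^0$ be the lower left corner of $y_p$ if $p>0$, and the origin if $p=0$.

**Step 3: a lower bound for increments of $D$.** We show that
$$
D(\sigma)-D(p)\ge\kappa(b)-\kappa(r+p)>0\qquad(0\le p<\sigma).\tag{6}
$$
The strict inequality is the hypothesis on $b$.

Put $b'=r+p$, $Z'=(x^1_{b'},x^2_{b'})$ and $Q=x^1_r$. Each $x^i$ is independent of $y$, by (3). Therefore
$$
\begin{aligned}
I(y:Z)&=I(x^1_b:x^2_b\mid y)-I(x^1_b:x^2_b),\\
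I(y_p:Z')&=I(x^1_{b'}:x^2_{b'}\mid y_p)-I(x^1_{b'}:x^2_{b'}).
\end{aligned}\tag{7}
$$

Both $x^1$ and $x^2$ determine $Q$, and they are independent given $W$. So $W$ determines $Q$, and $W\equiv(y,Q,d_b)$. Given $y$, both $x^1_b$ and $x^2_b$ determine $W$. Hence
$$I(x^1_b:x^2_b\mid y)=H(W\mid y)=H(Q,d_b\mid y).\tag{8}$$

The mixed second derivatives of the distance function are bounded in our region. So for $x',x''\in x_a$,
$$
\big||x'-y|-|x''-y|-|x'-y^0|+|x''-y^0|\big|\lesssim\delta^p|x'-x''|.
$$
Put $R=|x^1-y^0|$, and apply this with $x'=x^1$ in two ways.

- With $x''=x^2$, it gives $\big||x^2-y^0|-R\big|\le\delta^{b'-o(1)}$. Thus, given $y_p$, both $x^1_{b'}$ and $x^2_{b'}$ determine $(Q,R_{b'})$.
- With $x''$ the lower left corner of $Q$, it shows that $R_{b'}\equiv d_{b'}$ given $(y,Q)$.

Consequently
$$
I(x^1_{b'}:x^2_{b'}\mid y_p)\ge H(Q,R_{b'}\mid y_p)\ge H(Q,R_{b'}\mid y)=H(Q,d_{b'}\mid y).\tag{9}
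$$
Combine (7)–(9) with $I(x^1_{b'}:x^2_{b'})\le I(x^1_b:x^2_b)$. This gives
$$
\begin{aligned}
I(y_\sigma:Z)-I(y_p:Z)&\le I(y:Z)-I(y_p:Z')\\
&\le H(d_b\mid Q,d_{b'},y)\\
&\le H(d_b\mid d_{b'},y)=\sigma-p-\big(\kappa(b)-\kappa(b')\big),
\end{aligned}
$$
which is (6).

**Step 4: an upper bound for increments of $D$.** Let $0\le p<p+L\le\sigma$ and $0\le\lambda\le1$. Suppose that $g(p+\tau)-g(p)\ge\lambda\tau$ for $0\le\tau\le L$. We show that
$$
2\big(D(p+L)-D(p)\big)\le\big(c(L-t')_+-\lambda L\big)_+.\tag{10}
$$

Let $\ell$ be the line through $y$ with direction $\phi$. It is the perpendicular bisector of $x^1$ and $y+d^1\mathbf e_{\theta^2}$. The latter point is within $\delta^b$ of $x^2$. Since $|x^1-x^2|=\delta^{r+o(1)}$, the datum $Z$ determines $\ell_\sigma$.

Translate by $-y^0$ and dilate by $\delta^{-p}$. Let $z$ and $\ell'$ be the images of $y$ and $\ell$. Then $(Z,y_p)$ determines $\ell'_L$. For $\tau\le L$ we have
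$$
H(z_\tau\mid y_p)\ge(1+\lambda)\tau,\qquad H(\phi_\tau\mid z_L,y_p)\ge S\tau,\qquad\text{where } S=1-\frac{c(L-t')_+}{L}>0.
$$
The second bound follows from (5), whose right side is concave and vanishes at 0. Lemma 2 gives
$$I(y_{p+L}:Z\mid y_p)\ge L\min\{1,(1+\lambda+S)/2\}.$$
Since $D(p+L)-D(p)=L-I(y_{p+L}:Z\mid y_p)$, this is (10).

**Step 5: summing over scales.** The minimum of $g$ on $[(\sigma-t')_+,\sigma]$ is attained only at $\sigma$. Indeed, at any other minimizer $p$, (10) with $\lambda=0$ and $L=\sigma-p$ would contradict (6). Since $g(0)=0\le g(\sigma)$, it follows that $\sigma>t'$. It also follows that
$$
\lambda_*=\max_{0\le p<\sigma}\frac{g(\sigma)-g(p)}{\sigma-p}\in[0,1]
$$
exists and is attained at some $p_*\le\sigma-t'$.

The point $p_*$ minimizes $g(p)-\lambda_*p$ on $[0,\sigma]$. So (10) applies on $[p_*,\sigma]$ with $\lambda=\lambda_*$. Its left side is positive by (6). Hence $\lambda_*<c$, and
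$$
2\big(D(\sigma)-D(p_*)\big)+g(\sigma)-g(p_*)\le c(\sigma-p_*-t').\tag{11}
$$

To handle $[0,p_*]$, fix an integer $J$ and put $\lambda_i=i\lambda_*/J$. For $i<J$, let $p_i$ be the least minimizer of $g(p)-\lambda_ip$ on $[0,\sigma]$. Put $p_J=p_*$ and $L_i=p_{i+1}-p_i$. Then $0=p_0\le\cdots\le p_J$. By (10), and by the minimizing property of $p_{i+1}$,
$$
2\big(D(p_{i+1})-D(p_i)\big)\le(c-\lambda_i)L_i,\qquad g(p_{i+1})-g(p_i)\le\lambda_{i+1}L_i.
$$
Sum over $i$ and let $J\to\infty$ to get $2D(p_*)+g(p_*)\le cp_*$. Add (11) and use (6) with $p=0$:
$$
2\big(\kappa(b)-\kappa(r)\big)+g(b-r)\le c(b-r-t').
$$
As $\varepsilon\to0$, both $r$ and $t'$ tend to $t$. This gives (2), and $b-r>t'$ gives $t\le b/2$. ∎

## 6. Branching on circles forces sparse pins

**Lemma 5.** *Let $0<2a<b<1$. Suppose that $\kappa'(b)$ exists and is positive, $g'(b-a)$ exists, and $\Psi$ is differentiable at $(b,a)$. Then*
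$$m_b'(a)\le\big(-g'(b-a)\big)_+.$$

*Proof.* Put
$$A=\partial_1\Psi(b,a),\qquad B=\partial_2\Psi(b,a)=m_b'(a),\qquad S=\min\{1,1+g'(b-a)\}.$$
All three lie in $[0,1]$. We must show that $B\le1-S$, so we may assume $B>0$ and $S>0$. Since
$$\Psi(b,a)-\Psi(b-h,a)\le H(d_b\mid d_{b-h},y),$$
we have $A\le1-\kappa'(b)<1$.

Take $0<h<\min\{a,b/2-a\}$ and put $p=b-a-h$. Then
$$2p>b,\qquad p+2a>b,\qquad p>a+h.$$
Below, $o(h)$ refers to $h\to0$ and is uniform in $\tau\in[0,h]$.

**Linearization.** Let $y^0$ be the lower left corner of $y_p$, and write $x-y^0=R\,\mathbf e_\omega$. Then $|\omega-\theta|\lesssim\delta^p$. Let $\omega^0$ and $R^0$ be the left endpoints of $\omega_a$ and $R_{b-h}$. Put $W=(y_p,\omega^0,R^0)$, and define two bounded points
$$
z=\delta^{-p}(y-y^0)=\xi\,\mathbf e_{\omega^0}+\chi\,\mathbf e_{\omega^0+\pi/2},
$$
$$
\zeta=(\zeta^1,\zeta^2)=\big(\delta^{-a}(\omega-\omega^0),\ \delta^{-a}\delta^{-p}(R-R^0)\big).
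$$
The pair $(x,y_p)$ determines $(W,\zeta_h)$. Taylor's formula gives
$$
d=R-\delta^p\xi-\delta^p\chi\,(\omega-\omega^0)+O(\delta^{2p}+\delta^{p+2a}),\tag{12}
$$
and the error is $O(\delta^b)$.

By (12) and $p>a+h$, given $y$ we have
$$(W,\zeta_\tau)\equiv(R_{b-h+\tau},\omega_{a+\tau})\equiv(d_{b-h+\tau},\theta_{a+\tau}).$$
Differentiability of $\Psi$ therefore gives
$$
H(\zeta_\tau\mid W)\ge H(\zeta_\tau\mid W,y)=\Psi(b-h+\tau,a+\tau)-\Psi(b-h,a)=(A+B)\tau+o(h),\tag{13}
$$
$$
H(d_b\mid W,y)=\Psi(b,a)-\Psi(b-h,a)=Ah+o(h).\tag{14}
$$

**The complexity of $\chi$.** Let $\ell'$ be the line through $z$ with direction $\omega^0$. We have $H(z_\tau\mid y_p)\ge S\tau-o(h)$, by differentiability of $g$ at $b-a$. Also $H(\omega^0_\tau\mid y)=H(\theta_\tau\mid y)=\tau$, because $\tau\le a$. Since $\gamma(1,S)=S$, Lemma 2 gives
$$I(z_\tau:\ell'_\tau\mid y_p)\ge S\tau-o(h).$$
The datum $(x,y_p,\chi_\tau)$ determines $\ell'_\tau$, and $I(x:y\mid y_p)=0$. Hence
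$$
S\tau-o(h)\le I(y:x,\chi_\tau\mid y_p)\le H(\chi_\tau\mid x,y_p)\le H(\chi_\tau\mid\zeta_h,W).\tag{15}
$$

**Conclusion.** Let $\ell$ be the line through $\zeta$ with slope $\chi$. By (13), (15) and Lemma 2,
$$I(\zeta_h:\ell_h\mid W)\ge\gamma(S,A+B)\,h-o(h).$$
By (12), the intercept of $\ell$ is
$$\zeta^2-\chi\zeta^1=\delta^{-a}\delta^{-p}(d+\delta^p\xi-R^0)+O(\delta^h).$$
So $(W,y,d_b)$ determines $\ell_h$. Moreover, $I(\zeta_h:y\mid W)\le I(x:y\mid y_p)=0$. By (14),
$$
I(\zeta_h:\ell_h\mid W)\le I(\zeta_h:y,d_b\mid W)\le H(d_b\mid W,y)=Ah+o(h).
$$
Letting $h\to0$, we obtain
$$A\ge\min\{A+B,\ (A+B+S)/2,\ 1\}.$$
Since $B>0$ and $A<1$, this forces $A\ge B+S$. Hence $B\le1-S$. ∎

## 7. Proof of Proposition 3

Let $G$ be the set of $b\in(0,1)$ such that $\kappa'(b)>0$ and $\Psi$ is differentiable at $(b,a)$ for almost every $a$. By the theorems of Rademacher and Fubini, $\kappa'=0$ almost everywhere outside $G$. Put $G_0=\overline G\cup\{0\}$ and
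$$
F(b)=2\kappa(b)+(1+2c)M(b)-(c+1-\rho)\,b.
$$
This function is continuous, and $F(0)=0$. We claim that $F\le0$ on $G_0$.

Let $b\in G$. Lemma 4 applies and gives a scale $t\le b/2$. Let $t_0$ be the largest point of $G_0\cap[0,t]$. Then $\kappa(t)=\kappa(t_0)$, so (2) reads
$$
2\big(\kappa(b)-\kappa(t_0)\big)\le c(b-2t)-g(b-t).\tag{16}
$$

Since $2c\ge1$, we have $(1+2c)u_+\le2c+u$ for all $u\in[-1,1]$. Lemma 5 therefore gives
$$(1+2c)\,m_b'(a)\le2c-g'(b-a)\quad\text{for almost every }a\in(t_0,t).$$
Integrate, and use $m_b(t)=M(b)$ and $m_b(t_0)\le M(t_0)$:
$$
(1+2c)\big(M(b)-M(t_0)\big)\le2c(t-t_0)+g(b-t)-g(b-t_0).\tag{17}
$$
The right sides of (16) and (17) add up to
$$c(b-2t_0)-g(b-t_0)\le(c+1-\rho)(b-t_0).$$
Thus $F(b)\le F(t_0)$.

By continuity and compactness, every $b\in G_0$ admits some $t_0\in G_0$ with $t_0\le b/2$ and $F(b)\le F(t_0)$. Iterating gives $F(b)\le F(0)=0$, as claimed.

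Now take $b=\max G_0$, so that $\kappa(1)=\kappa(b)$. From $F(b)\le0$ and (1),
$$
(3+2c)\,\kappa(1)\le\big(c-(\rho-1)-(1+2c)(s-1)\big)_+.
$$
Substituting $c=1-\alpha$, we get
$$
H(d_1\mid y)=1-\kappa(1)\ge\min\Big\{1,\frac{(3-2\alpha)s+\rho+\alpha}{5-2\alpha}\Big\}.
$$
Let $\alpha\uparrow\alpha_*$. ∎

## 8. From points to sets

**Proposition 6.** *Let $s,\rho\ge1$ and $0<\beta<\Phi(s,\rho)$. The following holds for all sufficiently small $\varepsilon>0$. Let $\mu,\nu$ be compactly supported probability measures on $\mathbb R^2$ that vanish on lines. If $\mu$ is $(s-\varepsilon)$-Frostman and $\nu$ is $(\rho-\varepsilon)$-Frostman, then*
$$\mathcal H^\beta(\Delta_Y\operatorname{supp}\mu)>0\quad\text{for some }Y\in\operatorname{supp}\nu.$$

*Proof.* Suppose not. Then there is a counterexample $\mu,\nu$ with $\varepsilon=1/j$ for each $j\ge3$. Fix $j$ for now. Restrict the measures to small balls about distinct points of their supports, normalize, and apply a similarity. We may then assume that
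$$\operatorname{supp}\nu\subset B(0,1/20),\qquad\operatorname{supp}\mu\subset B((1,0),1/20).$$
Let $\Omega$ be given by Theorem C with exponent $s'=1-2/j$.

Write $X[n]$ for $X$ rounded down to the grid of spacing $2^{-n}$. Choose an oracle containing the following finite lists for every $n$.

1. The dyadic $2^{-n}$-squares of positive $\mu$-mass, in order of decreasing mass.
2. For each $y\in2^{-n}\mathbb Z^2$, the numbers $q\in2^{-n}\mathbb Z$ such that
$$\mu\{X:\big||X-y|-q\big|\le10\cdot2^{-n}\}\ge2^{-\beta n}.$$
There are $O(2^{\beta n})$ such numbers.

For any measure $\pi$ on strings and any string $V$, Kraft's inequality gives
$$
\pi\{U:K(U\mid V)<-\log\pi(U)-2\log n\}\le n^{-2}.\tag{18}
$$
Apply this to the distributions of $X[n]$ under $\mu$ and $Y[n]$ under $\nu$. For each fixed $Y$, apply it also with $V=Y[n]$ to two distributions: that of $X[n]$, and that of $(\arg(X-Y))[n]$ on $\{X:(X,Y)\in\Omega\}$.

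Let $Q_n(X)$ be the dyadic $2^{-n}$-square containing $X$. Its rank in the first list is at most $1/\mu(Q_n(X))$, so
$$K(X[n])\le-\log\mu(Q_n(X))+O(\log n).$$
By (18), Fubini's theorem and the Borel–Cantelli lemma, almost every $(X,Y)\in\Omega$ therefore satisfies, for all $n\ge2$,
$$
\begin{gathered}
K(X[n])\ge(s-1/j)n-O(\log n),\qquad K(Y[n])\ge(\rho-1/j)n-O(\log n),\\
K(X[n]\mid Y[n])\ge K(X[n])-O(\log n),\\
K\big((\arg(X-Y))[n]\ \big|\ Y[n]\big)\ge(1-2/j)n-O(\log n).
\end{gathered}\tag{19}
$$
The constants may depend on $j$, $X$ and $Y$.

For each $Y\in\operatorname{supp}\nu$, the image of $\mu$ under $X\mapsto|X-Y|$ is carried by an $\mathcal H^\beta$-null set. By the mass distribution principle, for $\mu$-almost every $X$, this image gives mass at least $2^{-\beta n}$ to $B(|X-Y|,2^{-n})$ for infinitely many $n$. For those $n$, the second list gives
$$
K\big(|X-Y|[n]\ \big|\ Y[n]\big)\le\beta n+O(\log n).\tag{20}
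$$

For each $j$, choose a pair $(X_j,Y_j)$ satisfying (19) for all $n\ge2$ and (20) for infinitely many $n$. Choose $n_j\ge j+10$ satisfying (20), so large that all the error terms for $n\le n_j$ are at most $n_j/j$.

With these oracles, the sequences $x=X_j[n_j]$ and $y=Y_j[n_j]$ satisfy the hypotheses of Proposition 3, by (19). But (20) gives $H(d_1\mid y)\le\beta<\Phi(s,\rho)$. This is a contradiction. ∎

**Proof of Theorem 1.**

(a) Suppose the assertion fails. By countable stability of dimension, there is $0<\beta<\Phi(s,\rho)$ such that $\{y:\dim\Delta_yE<\beta\}$ has dimension greater than $\rho$. Take $\varepsilon<s-1$ as in Proposition 6. Frostman's lemma gives an $(s-\varepsilon)$-Frostman probability measure $\mu$ with compact support $E'\subset E$.

Since $E'$ is compact, the Hausdorff content $\mathcal H^\beta_\infty(\Delta_yE')$ is upper semicontinuous in $y$. So the set $\{y:\mathcal H^\beta(\Delta_yE')=0\}$ is Borel. Its dimension is greater than $\rho$, so some compact subset of it supports a Frostman probability measure $\nu$ of exponent greater than $\rho$. Both measures have exponent greater than 1, so they vanish on lines. This contradicts Proposition 6.

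(b) Let $0<\beta<\Phi(s,s)$. Suppose first that $\dim(E\cap\ell)>\beta$ for some line $\ell$. Then every $y\in E\cap\ell$ has $\dim\Delta_yE>\beta$, since distance from $y$ is an isometry on each half of $\ell$.

Otherwise, take $\varepsilon<s-\beta$ as in Proposition 6 with $\rho=s$. An $(s-\varepsilon)$-Frostman probability measure $\mu$ with compact support in $E$ then vanishes on lines. Proposition 6 with $\nu=\mu$ gives $y\in E$ with $\dim\Delta_yE\ge\beta$.

(c) Apply (a) with $\rho=s_*$, noting that $\Phi(s,s_*)\ge\Phi(s_*,s_*)=1$. ∎

## References

[BIY] W. Burstein, A. Iosevich, A. Yavicoli, *Falconer's conjecture through descent and chaining*, arXiv:2611.14867.

[C+] P. Cholak, M. Csörnyei, N. Lutz, P. Lutz, E. Mayordomo, D. M. Stull, *Algorithmic information bounds for distances and orthogonal projections*, preprint; Theorem 6, as quoted in [IY].

[CS] M. Csörnyei, D. M. Stull, *Hyperplane incidences and distance sets in higher dimensions*, arXiv:2609.38742.

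[FS] J. B. Fiedler, D. M. Stull, *Dimension of pinned distance sets for semi-regular sets*, arXiv:2309.11701.

[GIOW] L. Guth, A. Iosevich, Y. Ou, H. Wang, *On Falconer's distance set problem in the plane*, Invent. Math. 219 (2020), 779–830.

[GLW] S. Gan, B. Liu, S. Wu, *Lebesgue measure of distance sets and $L^2$ ball inflation*, arXiv:2610.05015.

[HRSV] D. Hammer, A. Romashchenko, A. Shen, N. Vereshchagin, *Inequalities for Shannon entropy and Kolmogorov complexity*, J. Comput. System Sci. 60 (2000), 442–464.

[I+] K. Inami, J. Li, Y. Liang, B. Liu, F. Romero Acosta, *On the proof of Falconer distance conjecture*, arXiv:2611.13789.

[IY] A. Iosevich, A. Yavicoli, *Improved dimension bounds for Falconer's distance problem in the plane*, arXiv:2610.05500.

[KS] T. Keleti, P. Shmerkin, *New bounds on the dimensions of planar distance sets*, Geom. Funct. Anal. 29 (2019), 1886–1948.

[KT] N. H. Katz, G. Tardos, *A new entropy inequality for the Erdős distance problem*, Contemp. Math. 342 (2004), 119–126.

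[L] B. Liu, *Hausdorff dimension of pinned distance sets and the $L^2$-method*, arXiv:1810.08127.

[LV] M. Li, P. Vitányi, *An Introduction to Kolmogorov Complexity and Its Applications*, Springer.

[OAI] OpenAI, *The Falconer distance conjecture in all dimensions*, preprint, September 2026, github.com/openai/math.

[OSW] T. Orponen, P. Shmerkin, H. Wang, *Kaufman and Falconer estimates for radial projections and a continuum version of Beck's theorem*, arXiv:2209.00348.

[RW] K. Ren, H. Wang, *Furstenberg sets estimate in the plane*, arXiv:2308.08819.

[Sh] P. Shmerkin, *Improved bounds for the dimensions of planar distance sets*, J. Fractal Geom. 8 (2021), 27–51.

[ST] J. Solymosi, Cs. D. Tóth, *Distinct distances in the plane*, Discrete Comput. Geom. 25 (2001), 629–634.

[St] D. M. Stull, *Pinned distance sets using effective dimension*, arXiv:2207.12501.

[Sz] L. A. Székely, *Crossing numbers and hard Erdős problems in discrete geometry*, Combin. Probab. Comput. 6 (1997), 353–358.
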